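# Monadically NIP ω-categorical structures: exponential growth, well-quasi-ordering, and Thomas' conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an ω-categorical structure is monadically NIP if and only if its number of orbits on $n$-sets is at most exponential, if and only if its finite subsets are well-quasi-ordered. This proves a conjecture of Braunfeld and Laskowski and answers a question of Macpherson. We also prove that every such structure is interdefinable with a finitely bounded homogeneous structure and has finitely many reducts.

## 1. Introduction

Let $M$ be a countably infinite ω-categorical structure, and let $u_n(M)$ be the number of orbits of $\mathrm{Aut}(M)$ on $n$-element subsets. Following [1], $M$ is *monadically NIP* if no expansion of a model of its theory by unary predicates has the independence property.

For finite $S,S'\subseteq M$, write $S\le S'$ if some automorphism maps $S$ into $S'$. For homogeneous relational $M$, this is embeddability on the age of $M$. If the points of $S$ and $S'$ carry labels from a quasi-order, we also require that labels do not decrease. We abbreviate "well-quasi-order(ed)" to wqo.

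**Theorem A.** *The following are equivalent.*

1. *$M$ is monadically NIP.*
2. *There is $c$ with $u_n(M)\le c^n$ for all $n$.*
3. *The finite subsets of $M$ are wqo.*
4. *For every wqo $\Lambda$, the finite $\Lambda$-labelled subsets of $M$ are wqo.*

*Consequently, for every oligomorphic permutation group, the number of orbits on $n$-sets is either at most exponential, or eventually at least $\lfloor n/k\rfloor!$ for some $k$.*

**Theorem B.** *If $M$ is monadically NIP, then:*

1. *$M$ is interdefinable with a finitely bounded homogeneous structure in a finite relational language;*
2. *$M$ has finitely many first-order reducts up to interdefinability.*

*In particular, there are only countably many such $M$ up to bidefinability.*

One implication does not need ω-categoricity.

**Theorem C.** *If a complete theory is not monadically NIP, then the finite subsets of its monster model contain an infinite antichain with respect to elementary maps.*

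### Previous results

The equivalence of (1), (2) and (3) in Theorem A is Conjecture 1 of Braunfeld and Laskowski [6]. It extends a question of Macpherson [11, Question 2.2.7] and a conjecture of Braunfeld [5]. The implication (2)⇒(1), with the factorial lower bound, was proved in [6], and we use it. The implications (1)⇒(2), (1)⇒(4) and (3)⇒(1) are new. A weaker form of Theorem C, using four labels, was claimed in [6] and withdrawn in the corrigenda.

For monadically *stable* $M$, Lachlan [10] proved finite homogenizability and Braunfeld [5] proved subexponential growth. Bodor [3] proved finite boundedness for this class, and also Thomas' conjecture [18] that there are finitely many reducts. Building on Simon [16], Bodor [4] extended these conclusions to structures for which no polynomial $p$ satisfies $u_n\ge 2^n/p(n)$. Theorem B replaces the base 2 by an arbitrary constant, which brings in the tree-like structures. Simon [17] proved Thomas' conjecture for an incomparable class, the primitive NIP structures of rank one.

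For hereditary classes of graphs, Duron, Mählmann and Toruńczyk [9] showed that being wqo with two labels implies monadic NIP and bounded clique-width; see also Dumas and Lopez [8].

### Method

The results of [3, 4, 10] come from explicit classifications. We neither use nor obtain one. Our main tool is Proposition 3.4: in any monadically NIP theory, seven points of an indiscernible sequence suffice as parameters for the decomposition of the model along that sequence. With ω-categoricity this gives a definable splitting over boundedly many points (Theorem 4.3). The number seven is absolute, so the resulting bounds are uniform over all reducts. This uniformity gives Thomas' conjecture.

## 2. Preliminaries

We work in a saturated monster model $\mathfrak C$ of a complete theory $T$. Tuples are finite. A sequence is *endless* if its index order is infinite and has no endpoints.

**Fact 2.1** ([6, Theorem 1.1, as corrected]; see [7, §2.1]). If $T$ is monadically NIP, the following hold.

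- **(Dp)** Given two mutually indiscernible sequences of tuples and an element $y$, one of the sequences is indiscernible over $y$.
- **(Tr)** If an endless indiscernible sequence of tuples is indiscernible over each element of a set, then it is indiscernible over that set.

If $T$ is not monadically NIP, there are a formula $\varphi$, tuples $\bar a_i,\bar b_j$ and elements $c_{ij}$ ($i,j\in\mathbb N$) such that $\varphi(\bar a_i,\bar b_j,c_{i'j'})$ holds exactly when $(i,j)=(i',j')$.

**Fact 2.2** ([6, Theorem 1.2], applied to the Morleyization). If $M$ is ω-categorical and not monadically NIP, then for some $k$ we have $u_n(M)\ge\lfloor n/k\rfloor!$ for all large $n$.

**Fact 2.3** (Pouzet [14]; see [13, Theorem 5.1]). Suppose a hereditary class of finite structures in a finite relational language is wqo with labels from every wqo. Then it is defined by finitely many forbidden substructures.

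For a small set $C$, let $\sim_C$ denote Lascar equivalence over $C$. This is the transitive closure of the relation "$\bar x$ and $\bar x'$ occur in a common $\mathbb Z$-indexed $C$-indiscernible sequence". For finite $B$, put $G_B=\mathrm{Aut}(\mathfrak C/B)$, and let $H_B\trianglelefteq G_B$ be the subgroup fixing every $\sim_B$-class of tuples. We use these standard facts (see [15, Chapter 5]).

- **(L1)** Increasing tuples of equal length from an endless $C$-indiscernible sequence are $\sim_C$-equivalent.
- **(L2)** If $B\subseteq C$ and $\bar x\sim_C\bar x'$, then some $h\in H_B$ fixes $C$ pointwise and maps $\bar x$ to $\bar x'$. In particular, the $\sim_B$-classes are the $H_B$-orbits. Also $H_{B'}\le H_B$ for finite $B'\supseteq B$.
- **(L3)** If $T$ is ω-categorical, then $\sim_B$ on $n$-tuples is $B$-definable and has finitely many classes.

## 3. Seven points of an indiscernible sequence

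In this section $T$ is any monadically NIP theory. A *line* is a nonconstant indiscernible sequence of elements $I=(a_t)_{t\in\mathbb R}$. Its restriction to $U\subseteq\mathbb R$ is $I_U$. For any endless indiscernible sequence $I$ of elements, put
$$K(I)=\{y\in\mathfrak C: I\text{ is indiscernible over }y\}.$$

The first lemma is essentially known [2, 7].

**Lemma 3.1.** *Let $I$ be a line. Every element $y$ has a position $\mathrm{pos}(y)\in\mathbb R\cup\{\infty\}$ such that, for each open interval $J$, the sequence $I_J$ is indiscernible over $y$ if and only if $\mathrm{pos}(y)\notin J$.*

*Proof.* Call $J$ clean if $I_J$ is indiscernible over $y$. By (Tr), $I_J$ is then indiscernible over $y$ together with the rest of $I$. By (Dp), one of any two disjoint open intervals is clean. So at most one real number has no clean neighbourhood. Let $\mathrm{pos}(y)$ be this number, or $\infty$ if there is none.

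If $\mathrm{pos}(y)\notin J$, then $\mathrm{tp}(a_{t_1}\dots a_{t_n}/y)$ is locally constant on the connected space of increasing $n$-tuples from $J$. Hence $J$ is clean. ∎

Clearly $\mathrm{pos}(a_t)=t$. By (Tr), $I_J$ is indiscernible over the set of all elements with position outside $J$. In particular, the type over $y$ of a tuple from $I$ depends only on the order type of its indices over $\mathrm{pos}(y)$.

**Lemma 3.2.** *Let $Z$ be an endless sequence of tuples from $K(I)$ that is indiscernible over one element of $I$. Then $Z$ is indiscernible over every $y\notin K(I)$.*

*Proof.* By (Tr), $I$ is indiscernible over $Z$. So all elements of $I$ have the same type over $Z$, and $Z$ is indiscernible over each of them. By (Tr), $I$ and $Z$ are mutually indiscernible. Apply (Dp). ∎

**Lemma 3.3.** *Let $I$ be a line and $m\ge7$ an integer. Suppose $\mathrm{pos}(y)\notin(0,m+1)$ and $z\equiv_{a_1\dots a_m}y$. Put $s=\mathrm{pos}(z)$. Then $s\notin\{4,\dots,m-3\}$, and $I_{(3,m-2)\setminus\{s\}}$ is indiscernible over $z$.*

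*Proof.* Suppose not. Then $s\in(3,m-2)$.

*Step 1: a witness at two integer points.* Let $\bar u$ range over increasing tuples from $I_{<3}$, and $\bar v$ over increasing tuples from $I_{>m-2}$. For $t\in\{3,s,m-2\}$, the type of $\bar ua_t\bar v$ over $z$ depends only on $t$ and the two lengths.

If these types always agree for $t=3$ and $t=m-2$, we can move the entries of an increasing tuple across $s$ one at a time. Then $I_{\mathbb R\setminus\{s\}}$ is indiscernible over $z$. If they also agree with the types for $t=s$, then $I$ is indiscernible over $z$, which is false. So, whichever conclusion fails, there are integers $p,q\in[3,m-2]$ and fixed lengths such that
$$a_p\not\equiv_{z\bar u\bar v}a_q\quad\text{for all }\bar u,\bar v\text{ of these lengths.}\tag{1}$$

*Step 2: a second line.* Let $g$ be an automorphism fixing $a_1,\dots,a_m$ with $gy=z$. Let $I'=gI$, with position function $\mathrm{pos}'$. Then $\mathrm{pos}'(z)\notin(0,m+1)$.

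Put $J=(5/2,\,m-3/2)$, so $a_p,a_q\in I'_J$. By (1), every choice of $\bar u\bar v$ has an entry with $\mathrm{pos}'$ in $J$. Hence $\mathrm{pos}'$ lies in $J$ on a cofinite subset of $I_{<3}$ or on a cofinite subset of $I_{>m-2}$. By symmetry assume the former, and call this subset $D$.

Put $E=I'_{(0,5/2)}$ and $C=\{z,a_p,a_q\}$. Then $E$ is disjoint from $D$, contains $a_1$ and $a_2$, and is indiscernible over $D\cup C$.

*Step 3: $I$ and $D\cup E$ are indiscernible sets.* Take $d\in D\cap I_{(1,2)}$, and increasing tuples $\bar d_1$ from $D\cap I_{<1}$ and $\bar d_2$ from $D\cap I_{>2}$. As $a_1\equiv_Da_2$, we have $\bar d_1a_1d\bar d_2\equiv\bar d_1a_2d\bar d_2$. Thus adjacent transpositions preserve the types of increasing tuples, and $I$ is an indiscernible set. It follows that $D\cup\{e,e'\}$ is an indiscernible set for all $e,e'\in E$.

Consider a tuple of distinct elements of $D\cup E$ with an entry $e\in E$. Let $D_0$ be $D$ without the entries of the tuple. Ordered without endpoints, $D_0\cup\{e\}$ is indiscernible over each other entry, hence over all of them by (Tr). So $e$ can be replaced by an element of $D_0$ without changing the type. Repeating this shows that $D\cup E$ is an indiscernible set.

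*Step 4: contradiction.* By NIP, an infinite indiscernible set has a global average type. By Step 3, $I$ and $E$ have the same one, say $\mathfrak p$. Let $n=|\bar u\bar v|$, and choose $e_1,\dots,e_n$ with $e_i$ realizing $\mathfrak p$ over $C\cup I\cup E\cup\{e_1,\dots,e_{i-1}\}$.

The entries of $\bar u\bar v$ can be varied independently through infinite subsets of $I$ without changing the type over $C$. So we may replace them successively by $e_1,\dots,e_n$, which gives $\bar u\bar v\equiv_Ce_1\dots e_n$. The same argument applies to an increasing $n$-tuple $\bar w$ from $E$. Thus $\bar w\equiv_C\bar u\bar v$, and (1) gives $a_p\not\equiv_{z\bar w}a_q$. But $I'_J$ is indiscernible over $z\bar w$. ∎

**Proposition 3.4.** *Let $I$ be a nonconstant $\mathbb Q$-indexed indiscernible sequence of elements. Let $B$ be a finite set containing seven elements of $I$. If $\bar x\sim_B\bar x'$ are tuples from $K(I)$, then $\bar x\sim_{B\cup Y}\bar x'$ for every small $Y$ disjoint from $K(I)$.*

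*Proof.* Put $B_0=B\cap K(I)$. By (Tr), $I$ is indiscernible over $B_0\bar x\bar x'$. Reindex so that $a_1,\dots,a_7\in B$, and extend $I$ to a line $\hat I$ that is indiscernible over $B_0\bar x\bar x'$.

Let $Z_1,\dots,Z_n$ be $\mathbb Z$-indexed $B$-indiscernible sequences linking $\bar x$ to $\bar x'$. They involve countably many elements, each conjugate over $B$ to an entry of $\bar x$. By Lemma 3.3 with $m=7$, none of these has position 4. Choose a countable dense $U\subseteq(3,5)$ that contains 4 and avoids their positions. By the same lemma, every $Z_i$ lies in $K(\hat I_U)$.

Some automorphism $\sigma$ fixes $B_0\bar x\bar x'$ and maps $\hat I_U$ onto $I$. The sequences $\sigma Z_i$ link $\bar x$ to $\bar x'$ and lie in $K(I)$. They are indiscernible over $B_0$ and over $\sigma a_4\in I$. By Lemma 3.2 and (Tr), they are indiscernible over $B\cup Y$. ∎

## 4. Modules and the splitting theorem

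In Sections 4–7, $T$ is ω-categorical and monadically NIP. The following notions adapt modules of graphs and Jordan sets of permutation groups.

Let $B$ be finite. A set $X\subseteq\mathfrak C$ is a *$B$-module* if, whenever $\bar x\sim_B\bar x'$ are tuples from $X$ and $F$ is a finite set disjoint from $X$, some $h\in H_B$ fixes $F$ pointwise and maps $\bar x$ to $\bar x'$. It is a *Jordan* $B$-module if $h$ can always be chosen with $hX=X$. Both notions are $H_B$-invariant.

A *slice* of $X$ is its intersection with an $H_B$-invariant subset of $\mathfrak C$. By (L3), $X$ has finitely many slices.

**Lemma 4.1.** *Suppose that for each finite $X_0\subseteq X$ and each $y\notin X$, some $B$-module contains $X_0$ but not $y$. Then $X$ is a $B$-module. In particular, any intersection of $B$-modules is a $B$-module.*

*Proof.* It suffices to treat the intersection of two modules $X_1,X_2$. Let $\bar x\sim_B\bar x'$ lie in it, and let $F$ be finite and disjoint from it. Put $F_1=F\cap X_1$. As $X_2$ is a module, $\bar xF_1\sim_B\bar x'F_1$. These tuples lie in $X_1$, so $\bar xF\sim_B\bar x'F$. ∎

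**Lemma 4.2.** *Let $X$ be a Jordan $B$-module, and let $N$ be a slice of $X$ that is a $B$-module. Then $N$ and $X\setminus N$ are Jordan $B$-modules.*

*Proof.* Let $\bar x\sim_B\bar x'$ lie in $N$, and let $F_1\subseteq X\setminus N$ and $F_2\subseteq\mathfrak C\setminus X$ be finite. Then $\bar xF_1\sim_B\bar x'F_1$. This is witnessed by some $h\in H_B$ that fixes $F_2$ pointwise and preserves $X$, hence also $N$. So $N$ is Jordan.

It remains to show that the slice $X\setminus N$ is a module. Let $\bar x\sim_B\bar x'$ lie in it, and let $F_1\subseteq N$ and $F_2\subseteq\mathfrak C\setminus X$ be finite. Choose $h\in H_B$ that preserves $X$, fixes $F_2$ pointwise, and maps $\bar x$ to $\bar x'$. Then $hF_1\subseteq N$. So some $h'\in H_B$ fixes $\bar x'F_2$ pointwise and inverts $h$ on $F_1$. Take $h'h$. ∎

Taking $X=\mathfrak C$ gives the following.

> **(P)** The complement of an $H_B$-invariant $B$-module $N$ is a $B$-module. Hence the $H_B$-orbit of a tuple is determined by the orbits of its parts inside and outside $N$.

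Call a tuple *extendable* if it is an increasing tuple from a line.

**Theorem 4.3 (Splitting).** *Let $(b_1,\dots,b_{15})$ be extendable, and put $W=\{b_4,\dots,b_{10}\}$. There is a set $X$, definable over $b_1,\dots,b_{14}$, with $b_{15}\in X$ and $b_{11}\notin X$, such that:*

- *(a) $X$ is a $B$-module for every finite $B\supseteq W$;*
- *(b) for finite $B\supseteq W$ and tuples from $X$, $\bar x\sim_B\bar x'$ implies $\bar x\sim_{Bb_{11}}\bar x'$;*
- *(c) each finite subset of $X$ lies in a set $K$ that omits $b_{11}$ and is a Jordan $B$-module for every finite $B\supseteq W$.*

*Proof.* Take a line $I$ with $a_i=b_i$ for $i=1,\dots,15$. Let $\mathcal K$ consist of the sets $K(I_U)$, where $U$ is a countable dense subset of $(3,12)$ containing $4,\dots,11$. Each of them omits $b_{11}$. Each is a Jordan $B$-module for all finite $B\supseteq W$: apply Proposition 3.4 with $Y=I_U\cup F$, and then (L2).

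Let
$$X_0=\{y:\ \mathrm{pos}(y)\notin\{4,\dots,11\}\text{ and }I_{(3,12)\setminus\{\mathrm{pos}(y)\}}\text{ is indiscernible over }y\}.$$
Each $K(I_U)\in\mathcal K$ is contained in $X_0$, because $U$ is dense and types over $y$ depend only on order types over $\mathrm{pos}(y)$. Conversely, each finite subset of $X_0$ lies in a member of $\mathcal K$: choose $U$ avoiding its positions. By Lemma 4.1, $X_0$ is a $B$-module for every finite $B\supseteq W$.

Let $X$ be the intersection of the sets $gX_0$ over all automorphisms $g$ fixing $b_1,\dots,b_{14}$. By ω-categoricity, $X$ is definable over these points. It omits $b_{11}$, and it contains $b_{15}$ by Lemma 3.3 with $m=14$.

For $B\supseteq W$ we have $g^{-1}B\supseteq W$, so each $gX_0$ is a $B$-module. Lemma 4.1 gives (a). Statements (b) and (c) follow from $X\subseteq X_0$ and Proposition 3.4. ∎

We fix two functions.

- $L(n)$ is a number such that every sequence of $L(n)$ distinct elements has an extendable subsequence of length $n$. Put $L=L(15)$.
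- $e(k,\ell)$ is an upper bound for the number of $\sim_B$-classes of $\ell$-tuples when $|B|\le k$.

The second exists by (L3) and ω-categoricity. For the first, note that the extendable $n$-tuples form an invariant, hence definable, set. If $L(n)$ did not exist, Ramsey's theorem and compactness would give a line with no extendable increasing $n$-tuple.

Every reduct of $T$ is ω-categorical and monadically NIP, and indiscernible sequences stay indiscernible in it. **So the same functions $L(\cdot)$ and $e(\cdot,\cdot)$ work for all reducts.**

## 5. Exponential growth

For finite $B$, let $u_n(B)$ count the $H_B$-orbits of $n$-subsets of $\mathfrak C\setminus B$. Put $f(n)=\max_{|B|<L}u_n(B)$ and $c=f(1)$.

**Theorem 5.1.** $u_n(M)\le f(n)\le(4c)^n$.

*Proof.* The first inequality is clear. We claim that for $|D|\le L$,
$$u_n(D)\le\sum_{i+j=n}f(i)f(j).\tag{2}$$
This is trivial if $|D|<L$. Otherwise choose an extendable $(b_1,\dots,b_{15})$ in $D$, and let $X$ be given by Theorem 4.3. By (P), the $H_D$-orbit of a set $S$ is determined by those of $S\cap X$ and $S\setminus X$. By (b), the first of these is determined by the $H_{D\setminus\{b_{11}\}}$-orbit of $S\cap X$.

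Put $D'=D\setminus\{b_{15}\}$. By (P), $\mathfrak C\setminus X$ is a $D'$-definable $D'$-module. A $D'$-indiscernible sequence with one term in this module lies entirely in it. By (L1), such a sequence is therefore indiscernible over $D'b_{15}=D$. So $\sim_{D'}$ and $\sim_D$ agree outside $X$, and the $H_D$-orbit of $S\setminus X$ is determined by its $H_{D'}$-orbit. This proves (2).

Now let $|B|<L$. Every nonempty subset of $\mathfrak C\setminus B$ can be moved by $H_B$ to contain one of at most $c$ orbit representatives $a$. Applying (2) to $B\cup\{a\}$ gives
$$f(n+1)\le c\sum_{i+j=n}f(i)f(j).$$
As $f(0)=1$, it follows that $f(n)$ is at most $c^n$ times the $n$th Catalan number. ∎

## 6. Finite homogeneity, uniformly over reducts

**Proposition 6.1.** *For $|B|\le k$, the index $[G_B:H_B]$ is finite and is bounded in terms of $k$, $L$ and $e$.*

*Proof.* Put $\ell_L=1$ and $\ell_i=1+\ell_{i+1}\,e(k+i+1,\ell_{i+1})$ for $i<L$. Say that $g\in G_B$ *moves* a finite set $A$ over $B$ if $g\bar a\not\sim_B\bar a$, where $\bar a$ enumerates $A$. We show that an element $g_0\in G_B$ moving no set of size at most $\ell_0$ lies in $H_B$. The index is then at most $e(k,\ell_0)!$.

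Suppose that such a $g_0$ moves a set $A_{-1}$ over $B_0=B$. Assume inductively that $g_i\in G_{B_i}$ moves $A_{i-1}$ over $B_i$ but moves no set of size at most $\ell_i$. Let $A_i\subseteq A_{i-1}$ be a minimal set moved by $g_i$ over $B_i$. It is nonempty and disjoint from $B_i$. Choose $a_i\in A_i$ and put $B_{i+1}=B_i\cup\{a_i\}$.

Let $P$ consist of $a_i$ and the entries of representatives of all $\sim_{B_{i+1}}$-classes of $\ell_{i+1}$-tuples. As $|P|\le\ell_i$, some $g_{i+1}\in H_{B_i}g_i$ fixes $P$ pointwise. Over $B_{i+1}$, this element moves $A_i$ but no set of size at most $\ell_{i+1}$. So the induction continues.

We obtain distinct $a_0,\dots,a_{L-1}$ with $a_j\in A_i$ for $j\ge i$. Choose an extendable subsequence $(b_1,\dots,b_{15})$ and its set $X$, and let $b_{11}=a_i$. Then $b_1,\dots,b_{10}\in B_i$ and $b_{11},\dots,b_{15}\in A_i$. The sets
$$A'=(A_i\setminus X)\cup\{b_{12},b_{13},b_{14}\},\qquad A''=A_i\cap X$$
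omit $b_{15}$ and $b_{11}$ respectively. By minimality, $g_i$ moves neither of them over $B_i$.

Choose $g\in H_{B_i}g_i$ fixing $A'$ pointwise. It fixes $b_1,\dots,b_{14}$, so it preserves $X$. If $\bar a$ enumerates $A''$, then $g\bar a\sim_{B_i}\bar a$, and both tuples lie in the $B_i$-module $X$. So some $h\in H_{B_i}$ fixes $A_i\setminus X$ pointwise and maps $g\bar a$ to $\bar a$. Then $hg\in H_{B_i}g_i$ fixes $A_i$ pointwise, a contradiction. ∎

**Theorem 6.2.** *There is $r$, depending only on the functions $L$ and $e$, such that the type of every tuple is determined by the types of its subtuples of length at most $r$.*

*Proof.* Let $N$ bound $[G_W:H_W]$ for $|W|=7$, and put $r=L(4N+15)$. Let $A$ be finite with $|A|>r$, and let $f:A\to\mathfrak C$ be elementary on every proper subset. By induction, it suffices to show that $f$ is elementary.

Choose in $A$ an extendable tuple $b_1\dots b_{10}\,\bar c_1\dots\bar c_{N+1}\,b$, where each $\bar c_j$ has length four. Composing with an automorphism, assume that $f$ fixes this tuple. Put $W=\{b_4,\dots,b_{10}\}$, and let $z_j$ be the first entry of $\bar c_j$.

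Theorem 4.3, applied to $b_1\dots b_{10}\bar c_jb$, gives a $W$-module $X^j$ definable over $b_1\dots b_{10}\bar c_j$. It omits $z_j$. By indiscernibility, it contains all terms after $\bar c_j$. So $X_j=X^1\cap\dots\cap X^j$ is a $W$-module, and $z_{j+1}\in X_j\setminus X_{j+1}$.

Let $\bar a_j$ enumerate $A\cap X_j$, and put
$$\Delta_j=\{gH_W\in G_W/H_W:\ g\bar a_j\sim_Wf\bar a_j\}.$$
Then $\Delta_1\subseteq\dots\subseteq\Delta_{N+1}$. Also $\Delta_1\ne\emptyset$, since $f$ is elementary on $A\setminus\{z_1\}$. Hence $\Delta_j=\Delta_{j+1}$ for some $j\le N$.

Let $g$ be an automorphism agreeing with $f$ on $A\setminus\{z_{j+1}\}$. Then $gH_W\in\Delta_{j+1}=\Delta_j$, so $g\bar a_j\sim_Wf\bar a_j$. Now $g$ fixes the parameters of $X_j$, and $f$ fixes $z_{j+1}$. So both tuples lie in $X_j$. On $A\setminus X_j$, the maps $f$ and $g$ agree and take values outside $X_j$. As $X_j$ is a $W$-module, $f=hg|_A$ for some $h\in H_W$. ∎

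**Corollary 6.3.** *For each finite $B$ there is $r_B\ge1$ such that two tuples are $\sim_B$-equivalent whenever all their corresponding subtuples of length at most $r_B$ are.*

*Proof.* Expand $\mathfrak C$ by predicates for all $\sim_B$-classes. They are definable with parameters, so the expansion is monadically NIP. Its types are the $\sim_B$-classes, so it is ω-categorical. Apply Theorem 6.2. ∎

## 7. Well-quasi-ordering

### Removable blocks

Fix a finite $B$; in this subsection "module" means $B$-module. A nonempty Jordan module is *connected* if no proper nonempty slice of it is a module. Singletons are connected Jordan modules.

By Lemmas 4.1 and 4.2, the slices of a Jordan module $K$ that are modules form a finite Boolean algebra. Its atoms are connected Jordan modules, the *components* of $K$.

**Lemma 7.1.** *If $Y$ is a connected Jordan module, $K$ is a module, and $Y\not\subseteq K$, then $K\setminus Y$ is a module.*

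*Proof.* Let $N$ be the largest slice of $Y$ contained in $K$, and put $Z=(K\setminus Y)\cup N$. We check the criterion of Lemma 4.1 for a finite $Z_0\subseteq Z$ and a point $y\notin Z$.

If $y\notin K$, use $K$. Otherwise $y\in Y\setminus N$, so $y\sim_By'$ for some $y'\in Y\setminus K$. Choose $h\in H_B$ that preserves $Y$, fixes $Z_0\setminus Y$ pointwise, and maps $y'$ to $y$. Then $hN=N$, so the module $hK$ contains $Z_0$ but not $y$.

Thus $Z$ is a module, and so is $N=Z\cap Y$. As $N\ne Y$, connectedness gives $N=\emptyset$. ∎

**Lemma 7.2.** *Let $S$ be finite with $|S|\ge2$. There is a module $Y$ with $\emptyset\ne S\cap Y\ne S$ and the following property. For every Jordan module $K$ with $S\not\subseteq K$, some module $K'$ satisfies $S\cap K'=(S\cap K)\setminus Y$.*

We call such a $Y$ a *block* for $S$ over $B$.

*Proof.* Among connected Jordan modules $Y$ with $\emptyset\ne S\cap Y\ne S$, choose one with $S\cap Y$ maximal. If $Y\not\subseteq K$, use Lemma 7.1. If $Y\subseteq K$, then by connectedness $Y$ lies in one component $C$ of $K$. By maximality $S\cap C=S\cap Y$, and we take $K'=K\setminus C$. ∎

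### Bad sequences

Fix a wqo $\Lambda$. The finite sets being compared below are $\Lambda$-labelled, and subsets inherit labels. Write $S\le_BS'$ if some $h\in H_B$ maps $S$ into $S'$ without decreasing labels. A sequence $(S_n)_{n\in\mathbb N}$ is *bad* if $S_m\not\le_BS_n$ for all $m<n$.

We use Nash-Williams' minimal bad sequence argument [12]. Given a bad sequence, build a bad sequence of subsets of its members, choosing each term as small as possible in turn. Then the proper subsets of the new members are wqo.

A finite set $R$ is *invisible from $S$ over $B$* if $\bar x\sim_B\bar x'$ implies $\bar xR\sim_B\bar x'R$ for all tuples $\bar x,\bar x'$ from $S$. This holds if some $B$-module contains $S$ and is disjoint from $R$.

**Lemma 7.3.** *Suppose a family is wqo under $\le_B$, and $R$ is invisible over $B$ from each of its members. Then the family is wqo under $\le_{B\cup R}$.*

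*Proof.* Each member defines a partial function sending the $\sim_B$-class of an $r_B$-tuple $\bar x$ to the class of $\bar xR$. There are finitely many such functions. Given an infinite sequence of members, pass to a subsequence $(S_n)$ on which this function is constant and which is ascending, via maps $h_n\in H_B$ from $S_n$ to $S_{n+1}$.

By Corollary 6.3, each $h_n$ can be chosen to fix $R$ pointwise. By Proposition 6.1, two of the products $h_{n-1}\cdots h_1$ lie in the same coset of $H_{B\cup R}$ in $G_{B\cup R}$. Hence $h_{n-1}\cdots h_m\in H_{B\cup R}$ for some $m<n$. ∎

**Theorem 7.4.** *The finite $\Lambda$-labelled sets are wqo under $\le_\emptyset$.*

*Proof.* Suppose not. We construct finite sets $B_0=\emptyset$ and $B_{l+1}=B_l\cup R_l$, and $\le_{B_l}$-bad sequences $\mathcal S_l$. Each $S\in\mathcal S_l$ comes with a block $Y_S$ over $B_l$. We require:

1. $\emptyset\ne R_l\subseteq S\cap Y_S$ for all $S\in\mathcal S_l$.
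2. Up to $H_{B_{l+1}}$, each member of $\mathcal S_{l+1}$ is a subset of $S\setminus Y_S$ for some $S\in\mathcal S_l$.
3. No member of $\mathcal S_l$ meets both an $H_{B_l}$-invariant $B_l$-module and its complement.
4. There are no $S\in\mathcal S_l$ and $i<l$ such that $R_p$ is invisible from $S$ over $B_p$ for all $i\le p<l$.

*Construction.* At stage $l$ we are given a $\le_{B_l}$-bad sequence. Replace it by a minimal one. Only finitely many members have size at most one. By (P) and minimality, only finitely many violate (3), since there are finitely many invariant sets. For each $i<l$, the members are, up to $H_{B_i}$, proper subsets of members of $\mathcal S_i$, so they are wqo under $\le_{B_i}$. By repeated use of Lemma 7.3, only finitely many violate (4). Discard all these members.

For each remaining $S$, choose a block $Y_S$. Also choose a set $R_S\subseteq S\cap Y_S$ of bounded size that contains a representative of each $\sim_{B_l}$-class of $r_{B_l}$-tuples realized in $S\cap Y_S$. After passing to a subsequence and moving its members by $H_{B_l}$, we may assume that all $R_S$ equal one set $R_l$. This defines $\mathcal S_l$.

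To continue, we need the sets $S\setminus Y_S$ to contain a $\le_{B_{l+1}}$-bad sequence. Suppose instead that they are wqo. The sets $S\cap Y_S$ are wqo under $\le_{B_l}$ by minimality. So for some $S$ preceding $S'$ in $\mathcal S_l$ there are embeddings
$$h:S\cap Y_S\to S'\cap Y_{S'},\qquad h':S\setminus Y_S\to S'\setminus Y_{S'},$$
with $h\in H_{B_l}$ and $h'\in H_{B_{l+1}}$.

Let $\bar x$ be a tuple of length at most $r_{B_l}$ from $S\cap Y_S$, with representative $\bar x_0$ in $R_l$. Let $\bar y$ be a tuple from $S\setminus Y_S$. Since the blocks are modules,
$$(\bar x,\bar y)\sim_{B_l}(\bar x_0,\bar y)\sim_{B_l}(\bar x_0,h'\bar y)\sim_{B_l}(h\bar x,h'\bar y).$$
Corollary 6.3 gives $S\le_{B_l}S'$, contrary to badness. So the construction continues.

*Contradiction.* Given $j$, conditions (1) and (2) provide a chain $S^0\supseteq\dots\supseteq S^j$. Here $S^l$ is an $H_{B_l}$-image of a member of $\mathcal S_l$ and has a block $Y^l$ over $B_l$, with
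$$R_l\subseteq S^l\cap Y^l\quad(l\le j),\qquad S^{l+1}\subseteq S^l\setminus Y^l\quad(l<j).$$
In particular, the sets $R_l$ are pairwise disjoint.

Choose $a_l\in R_l$ for $l<L$, an extendable subsequence $(b_1,\dots,b_{15})$, and its set $X$. Let $b_{11}=a_i$ and $b_{15}=a_j$, and take a chain as above for this $j$.

The set $X$ is an $H_{B_j}$-invariant $B_j$-module containing $a_j\in S^j$. By (3), $S^j\subseteq X$. By Theorem 4.3(c), $S^j$ lies in a set $K$ that omits $a_i$ and is a Jordan $B_p$-module for all $p\ge i$. Let $l$ be least with $S^l\subseteq K$. As $a_i\in S^i$, we have $i<l\le j$.

For $i\le p<l$ we have $S^p\not\subseteq K$. Since $Y^p$ is a block, some $B_p$-module meets $S^p$ exactly in $(S^p\cap K)\setminus Y^p$. This module contains $S^l$ and is disjoint from $R_p$. So $R_p$ is invisible from $S^l$ over $B_p$ for all these $p$. This property is $H_{B_l}$-invariant, so it contradicts (4). ∎

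## 8. Antichains: proof of Theorem C

Let $T$ be any complete theory that is not monadically NIP. The antichain will consist of chains of large square grids joined by long thin strips. We show that embeddings cannot tear the strips. The "major side" of a cut used below is in the spirit of Robertson and Seymour's tangles.

### A minimal grid

Choose a formula $\varphi(\bar x,\bar y,z,\bar e)$, with parameters $\bar e$, and an array as in Fact 2.1, with $|\bar x|+|\bar y|$ minimal. Both $\bar x$ and $\bar y$ are nonempty. Put $n=|\bar x\bar yz\bar e|$.

By the product Ramsey theorem and compactness, we may assume that the array is indiscernible. That is, types over $\bar e$ are unchanged by increasing maps of the row indices $i$ and, independently, of the column indices $j$.

By minimality, no coordinate of $\bar a_i$ or $\bar b_j$ is constant or repeated. With indiscernibility, this implies that all points of the array are distinct and lie outside $\bar e$. Let $\Omega$ consist of these points and $\bar e$. For $U\subseteq\mathbb N^2$, let $A(U)$ be the set of entries of the tuples $\bar a_i\bar b_jc_{ij}$ with $(i,j)\in U$.

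Let $(P,Q)$ be a partition of a finite set. Each division of the variables $\bar x\bar yz$ into two groups gives a truth table for $\varphi(\cdot,\bar e')$, with one group evaluated in $P$ and the other in $Q$. Call $(P,Q)$ a *$\kappa$-cut over $\bar e'$* if every such table has at most $\kappa$ distinct rows and at most $\kappa$ distinct columns. This property passes to subsets and is preserved by elementary maps.

**Lemma 8.1.** *For every $\kappa$ there is $s=s(\kappa)$ with the following property. Let $J\subseteq\mathbb N$ be finite with $|J|\ge2s$, and let $(P,Q)$ be a $\kappa$-cut of $A(J\times J)$ over $\bar e$. Then one side contains the whole tuple $\bar a_i$ for all but fewer than $s$ indices $i\in J$.*

We call this the *major side*. It is the unique side containing more than half of the tuples $\bar a_i$, so it does not depend on $\kappa$.

*Proof.* We claim that, for large enough $s$, every $s\times s$ rectangle in $J\times J$ contains a pair $(i,j)$ with $\bar a_i\bar b_jc_{ij}$ entirely on one side.

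Otherwise take arbitrarily large counterexamples. Colour $(i,j)$ by the sides of the coordinates of $\bar a_i\bar b_jc_{ij}$, and by the line of the truth table given by the nonempty subtuple of $\bar a_i\bar b_j$ lying opposite to $c_{ij}$. The number of colours is bounded, so there are arbitrarily large monochromatic rectangles. On such a rectangle, the opposite subtuple can be replaced by one fixed tuple of parameters without changing any value $\varphi(\bar a_i,\bar b_j,c_{i'j'},\bar e)$. By compactness, this contradicts minimality. The claim follows.

Suppose now that neither side is as required. There are $s$ indices $i$ with $\bar a_i\not\subseteq P$. By the claim, fewer than $s$ indices $j$ have $\bar b_j\not\subseteq Q$. Symmetrically, fewer than $s$ have $\bar b_j\not\subseteq P$. This is impossible since $|J|\ge2s$. ∎

Give height $i$ to the entries of $\bar a_i$ and $\bar b_i$ and to each $c_{ij}$. Give height $-1$ to the entries of $\bar e$. The *cut at $h$* separates heights $\le h$ from heights $>h$. The point $c_{ij}$ *straddles* $h$ if $\min(i,j)\le h<\max(i,j)$. A set is *$k$-thin at $h$* if each of its points $c_{ij}$ straddling $h$ has $|i-j|\le k$.

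**Lemma 8.2.** *For every $k$ there is $\kappa(k)$ with the following property. If a finite $S\subseteq\Omega$ is $k$-thin at $h$, then its cut at $h$ is a $\kappa(k)$-cut over every $\bar e'\in\Omega^{|\bar e|}$.*

*Proof.* All row and column indices on the low side are at most $h+k$, and all those on the high side exceed $h-k$. For a tuple of length at most $n$ on either side, record:

- which coordinate of $\bar a$, $\bar b$, $c$ or $\bar e$ each entry is;
- the order relations among its indices and those of $\bar e'$;
- which of its indices lie in $[h-k,h+k]$, and their values.

There are boundedly many records. By indiscernibility, the record determines the type of the tuple over the other side together with $\bar e'$. ∎

### The antichain

Put
$$k=2s(\kappa(0))+1,\qquad s_1=s(\kappa(k)),\qquad d=2s_1+2k+2n+2,\qquad t=d^2+1.$$
For $\ell\ge d$ and $0\le q<t$, let $D^\ell_q=[q\ell,q\ell+d)^2$, and define
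$$U_\ell=\{(i,j)\in[0,t\ell)^2:|i-j|\le k\}\ \cup\ \bigcup_{q<t}D^\ell_q,\qquad A_\ell=A(U_\ell).$$
We show that if $\ell'>d+d|A_\ell|$, there is no elementary map $f:A_\ell\cup\bar e\to A_{\ell'}\cup\bar e$. A rapidly increasing sequence of values of $\ell$ then gives an infinite antichain.

Suppose that $f$ exists. Each point of $A_{\ell'}$ straddles fewer than $d$ integers. So for $0<p<t$ we can choose $h_p\in[(p-1)\ell'+d,\,p\ell')$ straddled by no point of $f(A_\ell)$. Put $h_0=-1$ and $h_t=t\ell'$. By Lemma 8.2, the cut at each $h_p$ pulls back under $f$ to a $\kappa(0)$-cut of $A_\ell$ over $\bar e$.

Consecutive diagonal $k\times k$ squares of $U_\ell$ share $2s(\kappa(0))$ rows, so they have the same major side for each of these cuts. Every $D^\ell_q$ contains such a square. Hence, for each $p$, all the squares $D^\ell_q$ have the same major side at $h_p$.

At $h_0$ this is the high side, since the low side has fewer than $n$ points. At $h_t$ it is the low side. Fix $p$ such that it is high at $h_p$ and low at $h_{p+1}$.

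The $t>d^2$ sets $A(D^\ell_q)$ are pairwise disjoint. So for some $q$, the set $S=f(A(D^\ell_q))$ contains none of the $d^2$ points $c_{ij}$ with $(i,j)\in D^{\ell'}_p$. Then $S$ is $k$-thin at every $h\in[h_p,h_{p+1}]$. It also has at most $n+2k+1$ points of each height in $(h_p,h_{p+1}]$.

By Lemmas 8.1 and 8.2, each of these cuts has a major side on $A(D^\ell_q)$. This side changes from high to low between some $h$ and $h+1$. Therefore more than $d-2s_1>n+2k+1$ of the disjoint tuples $f(\bar a_i)$ in $S$ lie entirely at height $h+1$. This contradiction proves Theorem C. ∎

## 9. Proofs of Theorems A and B

Every finite subset of $\mathfrak C$ is conjugate to a subset of $M$, and every finite elementary map in $M$ extends to an automorphism. So the results above transfer to $M$.

*Theorem A.* The implication (1)⇒(2) is Theorem 5.1. Fact 2.2 gives its converse and, applied to the closure of an oligomorphic group, the gap statement. Theorem 7.4 gives (1)⇒(4), and (4)⇒(3) is trivial. Theorem C gives (3)⇒(1). ∎

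*Theorem B.* By Theorem 6.2, $M$ is interdefinable with the homogeneous structure whose relations are the finitely many orbits of $r$-tuples. Its age is wqo with labels from any wqo by Theorem 7.4. So it is finitely bounded by Fact 2.3. Up to renaming symbols, there are only countably many finitely bounded homogeneous structures.

The same $r$ works for every reduct of $M$, because it depends only on $L(\cdot)$ and $e(\cdot,\cdot)$. So each reduct is determined up to interdefinability by its definable $r$-ary relations. These are unions of the finitely many $\mathrm{Aut}(M)$-orbits on $M^r$. Hence there are finitely many reducts. ∎
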